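\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bdy}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Splitting stabilizers and higher dimensional filling in $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for $n\ge3$ the group $\Out(F_n)$ satisfies a polynomial isoperimetric inequality in its top dimension: a $(2n-4)$-cycle of volume $V$ in the spine of outer space bounds a chain of volume $O(V^7)$. The previously known bound was exponential. We also prove that in every dimension the filling function of $\Out(F_n)$ agrees, up to a polynomial factor, with the largest filling function of a stabilizer of a one-edge free splitting. As an application we determine which of the higher dimensional Dehn functions of $\Out(F_3)$ are polynomially bounded: all of them are.
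\end{abstract}

Given a group acting properly and cocompactly on a contractible complex, the \emph{filling function} $\FV^{k+1}(V)$ measures the volume needed to fill a $k$-cycle of volume $V$. It is the homological counterpart of the $k$-dimensional Dehn function $\delta^k$, which measures fillings of $k$-spheres by balls. Mapping class groups are automatic \cite{Mosher}, so their filling functions are polynomially bounded in all dimensions \cite{ECHLPT}. The filling functions of a nonuniform arithmetic lattice are Euclidean below the rank and jump to superpolynomial at the rank \cite{LY}.

For $\Out(F_n)$, Hatcher and Vogtmann obtained exponential upper bounds in all dimensions \cite{HV}. For loops this bound is sharp once $n\ge3$, by work of Bridson and Vogtmann \cite{BV95,BV12} and of Handel and Mosher \cite{HM}. Question~37 of \cite{BVsurvey} asks for the higher dimensional functions. The spine of outer space has dimension $2n-3$, so the last function which can be nontrivial is $\FV^{2n-3}$, and one might ask whether exponential behavior persists up to that dimension. It does not:

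\begin{theorem}\label{ThmTop}
For every $n\ge3$,
$$V^{\frac{2n-3}{2n-4}}\;\preceq\;\FV^{2n-3}_{\Out(F_n)}(V)\;\preceq\;V^7 .$$
\end{theorem}

The lower bound comes from a free abelian subgroup, and the content of the theorem is the upper bound. Its proof gives information in the other dimensions as well:
\begin{itemize}
\item[$*$] Theorem~\ref{ThmReduction} reduces the filling problem for $\Out(F_n)$, in each dimension and up to a polynomial factor, to the filling problem for stabilizers of one-edge free splittings.
\item[$*$] Corollary~\ref{CorRankThree} says that in $\Out(F_3)$ only loops are hard to fill.
\end{itemize}

\subsection*{Reduction to splitting stabilizers, and an application.}

Let $\K$ be the spine of outer space. Given a free splitting $S$ of $F_n$ with one orbit of edges, let $\K^S\subset\K$ be spanned by the marked graphs which collapse onto $S$. This is a geometric model for the stabilizer $\Stab(S)$, and up to the action of $\Out(F_n)$ there are only finitely many choices of $S$. Handel and Mosher proved that $\Stab(S)$ is a Lipschitz retract of $\Out(F_n)$. Hence a cycle which is hard to fill in $\K^S$ is hard to fill in $\K$. We prove a converse.

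\begin{theorem}\label{ThmReduction}
Given $n\ge3$ and $k\ge1$, let $\Phi$ be the maximum of the functions $\FV^{k+1}_{\K^S}$ over all one-edge free splittings $S$. Then $\Phi\preceq\FV^{k+1}_{\K}$, and there is a constant $C$ such that
$$\FV^{k+1}_{\K}(V)\le CV^6\bigl(1+\Phi(CV)\bigr).$$
\end{theorem}

The group $\Stab(S)$ is virtually an extension whose kernel is a product of at most two free groups and whose quotient has dimension at most $2n-5$. A $(2n-4)$-cycle in such a group can be filled inside the fibers (Lemma~\ref{LemmaFibers}), and this is how Theorem~\ref{ThmTop} will follow.

\begin{corollary}\label{CorRankThree}
The Dehn function $\delta^1$ of $\Out(F_3)$ is exponential, $\delta^2(V)\preceq V^7$, and $\delta^k$ is at most linear for $k\ge3$.
\end{corollary}

\begin{proof}
The first statement is in \cite{BV95,HV}. The second follows from Theorem~\ref{ThmTop}, because $\delta^2\preceq\FV^3$. The third holds because the spine has dimension~$3$.
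\end{proof}

\subparagraph{Remark.} These results answer only part of the question of Bridson and Vogtmann. The exponent $7$ is probably far from optimal, and we do not treat $\Aut(F_n)$. For $2\le k\le 2n-5$, Theorem~\ref{ThmReduction} transfers the problem to the stabilizers without solving it there.

\subsection*{Proof of the reduction.}

The retraction of \cite{HM} pulls apart the overlapping translates of a minimal subtree, and then selects attaching points by projecting fixed points of $\bdy F_n$. Since those boundary points do not depend on the marked graph, the construction commutes with forest collapses. We use the same device to retract onto $\K^\Sigma$ gradually, for a splitting $\Sigma$ near a given cycle $z$. A fixed boundary point roots the tree along which a marked graph crosses $\Sigma$, and we unfold the marked graph by pruning that tree toward its root. Each stage commutes with forest collapses, so the number of simplices of $z$ never grows.

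If $z$ has volume $V$, the number of stages can be exponential in $V$. Here is the typical reason. Take the rose with petals $a,b,cw$, where $w$ is the image of $a$ under the $V$th power of an exponentially growing automorphism of $\langle a,b\rangle$. This rose is at distance $O(V)$ from the rose $a,b,c$, but unfolding slides one end of the third petal along the whole of $w$. Notice that the splitting $S$ dual to that petal survives the slide. So we do not perform the slide on $z$. We pass directly to its outcome, and record the difference as a cycle in $\K^S$ of volume $O(V)$.

The work is to order the prunings, for all vertices of $z$ at once, so that only polynomially many slides occur and no vertex is involved in two of them at the same time.

\subparagraph{Antecedents.} Our unfolding is a combinatorial form of Hatcher's surgery on sphere systems \cite{Hatcher}, which also underlies the exponential bounds of \cite{HV}. We describe it using a version of Guirardel's core \cite{Guirardel}. Grouping exponentially many elementary steps into few phases, and counting the phases by a doubling argument, are ideas from interval exchanges and normal curves \cite{Zorich,AHT,EN}.

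\subsection*{Contents.}

Section~\ref{SecPrelim} reviews filling functions, the spine, and the subcomplexes $\K^S$. Section~\ref{SecUnfold} constructs the unfolding. Section~\ref{SecCount} contains the counting lemmas, each of which concerns a single marked graph. Section~\ref{SecMoves} applies them to a cycle and proves Theorems~\ref{ThmTop} and~\ref{ThmReduction}.

\section{Preliminaries}\label{SecPrelim}

Throughout, $F=F_n$ with $n\ge3$. The letter $C$ and the notation $O(\cdot)$ stand for constants which depend only on $n$ and on the dimension $k$.

\subsection{Filling functions}

Let a group $\Gamma$ act properly and cocompactly on a contractible complex $X$. Chains are integral, and the \emph{volume} $\norm c$ of a chain is its $\ell^1$ norm. For $k\ge1$, let $\FV^{k+1}_X(V)$ be the least number such that each $k$-cycle of volume at most $V$ bounds a chain of at most that volume. It is finite, because connected cycles of bounded volume fall into finitely many orbits.

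Write $f\preceq g$ if $f(V)\le Ag(AV+A)+AV+A$ for some $A$. Up to the resulting equivalence, $\FV^{k+1}_X$ depends only on $\Gamma$ and is unchanged by passing to a finite index subgroup \cite{Young}; we then write $\FV^{k+1}_\Gamma$. For $k\ge2$ one has $\delta^k\preceq\FV^{k+1}$ \cite{ABDY}.

\subsection{Cuts, trees, and the spine}

A \emph{cut} is a subset of $\bdy F$ which is open and closed. It is \emph{trivial} if it is $\emptyset$ or $\bdy F$. Two cuts $X,Y$ \emph{cross} if $X\cap Y$, $X\setminus Y$, $Y\setminus X$ and $X^c\cap Y^c$ are all nonempty.

By a \emph{tree} we mean a simplicial tree with a cocompact action of $F$ having trivial edge stabilizers. We do not require the action to be minimal. An oriented edge $e$ points into a half-tree, and \emph{the cut of $e$}, denoted $X(e)$, is the accumulation set in $\bdy F$ of the elements moving a base point into that half-tree. It is nontrivial exactly when $e$ lies in the minimal subtree. We use two standard facts.
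\begin{description}
\item[(T1)] The nontrivial cuts of a tree form a pairwise noncrossing family, invariant under $F$ and under complementation, with at most $3n-3$ orbits. Every invariant noncrossing family of nontrivial cuts with finitely many orbits comes from a minimal tree, unique up to subdivision \cite{Dunwoody}.
\item[(T2)] Given a tree and a nontrivial cut $X$, the edges whose cuts cross $X$ form a finite subtree, the \emph{track} of $X$. If the track is empty and $X$ is not a cut of the tree, there is a unique vertex such that the cut of every edge pointing away from it is contained in $X$ or in $X^c$.
\end{description}
Here and below, an orbit of cuts includes their complements.

We identify a free splitting with its family of cuts. The vertices of the spine $\K$ are the families $G$ whose trees have free actions, and the simplices are the chains under inclusion. Thus $G'\subset G$ means that $G'$ is a forest collapse of $G$. The spine is contractible of dimension $2n-3$, and $\Out(F)$ acts on it properly and cocompactly \cite{CV}. Distance in its $1$-skeleton is denoted~$d$.

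Consider a tree with a free action, and a vertex $v$ of its minimal subtree. A \emph{direction} at $v$ is the cut of an edge pointing away from $v$, provided this cut is nonempty. There are at most $2n$ directions at $v$, and at most $2n-2$ orbits of vertices have three or more. One may add to the family of cuts the orbits of any disjoint nontrivial unions of directions at $v$, and the result is again a vertex of $\K$. A union which includes at least two directions and omits at least two is not a cut of the original tree, and it determines~$v$.

\subsection{Splittings, their stabilizers, and their subcomplexes}

A \emph{one-edge splitting} $S$ is a noncrossing family consisting of one orbit. Let $\K^S$ be the full subcomplex of $\K$ on the vertices $G\supset S$. The group $\Stab(S)$ acts on it properly and cocompactly.

\begin{lemma}\label{LemmaRetract}
$\K^S$ is contractible, and $\FV^{k+1}_{\K^S}\preceq\FV^{k+1}_\K$ for all $k \ge 1$.
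\end{lemma}

\begin{proof}
Let $\K^S_0\subset\K^S$ be spanned by the marked graphs in which removing the edge dual to $S$ leaves no vertex of valence one. In \cite[Section~3]{HM} it is shown that there is a retraction from the vertices of $\K$ to the vertices of $\K^S_0$ taking adjacent vertices to adjacent or equal ones. These are flag complexes, so the retraction extends simplicially. Hence $\K^S_0$ is contractible and its filling functions are at most those of $\K$.

If $G$ is a vertex of $\K^S$ outside $\K^S_0$, then the edge dual to $S$ is a loop at a trivalent vertex. Collapsing the third edge at that vertex defines an order preserving map $\rho\colon\K^S\to\K^S_0$ with $\rho(G)\subset G$, which is the identity on $\K^S_0$. So $\K^S$ deformation retracts to $\K^S_0$, and both are models for $\Stab(S)$.
\end{proof}

If $S$ is nonseparating, with vertex group $A$ of rank $n-1$, then $\Stab(S)$ is virtually the group of pairs of automorphisms of $A$ lying in a common outer class. If $S$ is separating, with vertex groups $A_1,A_2$, then $\Stab(S)$ is virtually $\Aut(A_1)\times\Aut(A_2)$. See \cite[Section~3.1]{HM}.

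\begin{lemma}\label{LemmaFibers}
$\FV^{2n-3}_{\K^S}(V)\le CV^2$.
\end{lemma}

\begin{proof}
Put $k=2n-4$. By the description above, some finite index subgroup $\Gamma$ of $\Stab(S)$ is an extension of a group $Q$ by a product of one or two finite rank free groups. Here $Q$ is a torsion free, finite index subgroup of the product of the outer automorphism groups of the noncyclic vertex groups. It acts freely and cocompactly on a product of spines, of dimension at most $2n-5=k-1$.

The usual classifying space for an extension \cite[Sections 6.1, 7.1]{Geoghegan} gives a contractible, free, cocompact $\Gamma$-complex with cells $\sigma\times\eta$. Here $\sigma$ is a cell of the product of spines, and $\eta$ is a cell of a tree or of a product of two trees. The boundary of $\sigma\times\eta$ is $\pm\sigma\times\bdy\eta$ plus cells lying over cells of dimension less than $\dim\sigma$.

A $k$-cycle $z$ has terms only over cells of dimensions $k-1$ and $k-2$. Its part over a $(k-1)$-cell is a $1$-cycle in the fiber, which bounds a $2$-chain whose volume is at most the square of its own. The sum $c$ of these chains has $\norm c\le\norm z^2$. With the appropriate signs, $z-\bdy c$ lies over $(k-2)$-cells. Its part over each of them is a $2$-cycle in a contractible complex of dimension at most two, and so is zero. Thus $z=\bdy c$.
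\end{proof}

\section{Unfolding toward a splitting}\label{SecUnfold}

In this section and the next we fix a one-edge splitting $\Sigma$ with tree $R$, an oriented edge $r$ of $R$ with cut $P$, and a point $\xi\in\bdy F$. Call the points of $P$ \emph{black} and the others \emph{white}. A subset of $\bdy F$ is \emph{mixed} if it contains points of both colors, and otherwise it is \emph{monochrome}.

\subsection{Unfolding one marked graph}

Let $G$ be a vertex of $\K$, with minimal tree $T$ having no vertices of valence two, and let $\tau=\tau(G)$ be the track of $P$ in $T$. If $\tau$ is empty, the unfolding will leave $G$ unchanged. Assume for now that $\tau$ is not empty.

The \emph{root} of $\tau$ is its vertex nearest to $\xi$. Orient each edge $e$ of $\tau$ away from the root, so that $\xi\notin X(e)$. We say that $e'$ is \emph{beyond} $e$ if $X(e')\subsetneq X(e)$. Two edges of $\tau$ are \emph{incomparable} if their cuts are disjoint.

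For each edge $e$ of $T$, let $R_e\subset R$ be the track of $X(e)$, or the vertex given by (T2) if that track is empty. For each vertex $v$ of $T$, let $R_v$ be the convex hull of the $R_e$ with $e$ incident to $v$. These finite subtrees depend equivariantly on the cell of $T$, and they have the following property.
\begin{itemize}
\item[$(*)$] $R_x$ contains $r$ if and only if the cell $x$ lies in $\tau$. Otherwise $R_x$ lies on the black or the white side of $r$, according to the color of the component of $T-\tau$ containing $x$.
\end{itemize}
To see this, let $e$ be an edge outside $\tau$, pointing away from it. Then $X(e)$ is monochrome, say $X(e)\subsetneq P$. An edge of $R$ which crosses $X(e)$ has black points on both sides, so it is on the black side of $r$. If there is no such edge, the vertex $R_e$ is on the black side, since $P$ lies in neither $X(e)$ nor $X(e)^c$. The statement for vertices follows.

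\paragraph{The unfolded tree.} Suppose that some edges of $\tau$ are designated as \emph{pruned}, in such a way that every edge beyond a pruned edge is pruned. The terminal vertex of a pruned edge is also called pruned. For each pruned cell $x$ and each $g\in F$, delete the open edge $gr$ from $R_{gx}$. Let $D$ be the graph with one cell $(x,Q)$ for each cell $x$ of $T$ and each component $Q$ of what remains of $R_x$. Incidence is defined by the inclusions $R_e\subset R_v$. This makes sense because all edges of $\tau$ at a pruned vertex are pruned.

The group $F$ acts freely on $D$, and there is an equivariant map $D\to T$. For an unpruned cell $x$ of $\tau$, let $\wh x=(x,Q)$ where $Q$ contains $r$. These cells form a copy $\wh\tau\subset D$ of the unpruned part of $\tau$. A \emph{step} consists of pruning one more edge, all edges beyond which are already pruned.

\begin{lemma}\label{LemmaStep}
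\quad
\begin{enumerate}
\item $D$ is a tree, and the ends of each component of $D-\wh\tau$ have a single color.
\item Consider a step which prunes $e$, and let $Y=X(\wh e)$. It replaces the orbit of $\wh e$ by the orbits of two edges with a common initial vertex, whose cuts are
$$B=Y\cap P\qquad\text{and}\qquad W=Y\setminus P .$$
The cuts of all other edges are unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
If nothing is pruned then $D=T$. Consider a step which prunes $e$, with initial vertex $u$ and terminal vertex $v$. Deleting $r$ from $R_e$ and $R_v$ splits each of $\wh e$ and $\wh v$ into a black and a white copy. Each other edge at $\wh v$ has its component on one side of $r$, and is attached to the corresponding copy. Since $r$ is not deleted from $R_u$, the two copies of $\wh e$ have the same initial vertex. So the old quotient graph $D/F$ is obtained from the new one by folding two edges with distinct terminal vertices. Such a fold is a homotopy equivalence, and so $D$ is a tree by induction.

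For a cell $(x,Q)$ outside $\wh\tau$, the subtree $Q$ lies on one side of $r$, and this side is the same for incident cells outside $\wh\tau$. By $(*)$, applied to cells far from $\tau$, the side agrees with the color of every end of the component. This proves~(1).

The midpoint of $\wh e$ has two preimages under the fold, and the midpoint of an edge outside its orbit has one. So $Y$ is the union of the cuts of the two copies, and the other cuts do not change. By (1) the cut of the black copy is black and that of the white copy is white.
\end{proof}

The nontrivial cuts of $D$ form a vertex $D(G)$ of $\K$. In a step, $B$ and $W$ are disjoint unions of directions at $\wh v$, or else $Y$ is trivial. In either case, adding their nontrivial orbits to the old $D(G)$ gives a vertex of $\K$ which contains the new $D(G)$. Hence a step moves $D(G)$ a distance at most~$2$.

We will need Lemma~\ref{LemmaStep} in a translated form. Let $(e,Q)$ be any oriented edge of $D$, with cut $Y$, and suppose that a step deletes the edge $s$ from $Q$. Call the deletion \emph{forward} if $(e,Q)$ is a translate of the edge being split, and \emph{backward} if it is a translate of its reverse. Let $Q'$ be one of the two resulting components, and let $H$ be the cut of $s$ pointing away from $Q'$. Then
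\begin{equation}\label{EqUpdate}
X(e,Q')=\begin{cases}Y\setminus H&\text{if the deletion is forward,}\\ Y\cup H&\text{if it is backward.}\end{cases}
\end{equation}
In the backward case, $H\setminus Y$ is a cut of the edge given by the other component. In particular:
\begin{itemize}
\item[$(**)$] If the deletion is backward and $H\cap Y=\emptyset$, then $D(G)\supset\Sigma$ after the step.
\end{itemize}

\paragraph{Active edges.} We say that $G$ is \emph{finished} when $D(G)\supset\Sigma$. For an unpruned edge $e$ of $\tau$, write $Y(e)=X(\wh e)$; this cut changes as the unfolding proceeds. Call $e$ \emph{active} if $Y(e)$ is mixed. If some edge beyond $e$ is active then so is $e$. An \emph{active leaf} is an active edge with no active edge beyond it.

\begin{lemma}\label{LemmaActive}
\quad
\begin{enumerate}
\item Pruning an inactive edge does not change $D(G)$.
\item If an active edge $e$ is pruned when $Y(e)^c$ is monochrome, then $G$ is finished after that step.
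\item Once $G$ is finished it remains finished.
\item So long as $G$ is unfinished, an inactive edge remains inactive. Hence the number of active leaves does not increase.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the cuts $B,W$ are $Y(e)$ and $\emptyset$, and in (2) one of them is $P$ or $P^c$. A cut of $\Sigma$ does not cross $P$, so a step which splits an edge with such a cut falls under (1) or (2). This proves (3).

For (4), let $Y=Y(e)$ be monochrome and apply \eqref{EqUpdate} to $\wh e$, with $Q'$ the component containing $r$. The cut $H$ points away from $r$, so it is monochrome. Clearly $Y\setminus H$ is monochrome. In the backward case $H$ meets $Y$ by $(**)$, so $Y\cup H$ is monochrome.
\end{proof}

\subsection{Unfolding a subcomplex}

Let $Z$ be a finite subcomplex of $\K$. Let $\X$ be the set of all cuts $X(e)$, where $e$ is an edge of $\tau(G)$ for some vertex $G$ of $Z$. A \emph{schedule} is an ordering $X_1,\dots,X_m$ of $\X$ in which each cut comes after all of its proper subsets. At time $t$ we prune, in each $\tau(G)$, the edge with cut $X_t$ if there is one. Let $D_t(G)$ be the resulting vertex of $\K$, so that $D_0(G)=G$.

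\begin{lemma}\label{LemmaSimplicial}
If $G'\subset G$ then $D_t(G')\subset D_t(G)$. If $G'$ has a step at time $t$ then so does $G$, with the same cuts $B$ and $W$. Thus each $D_t\colon Z\to\K$ is simplicial. Also, $G\mapsto D_m(G)\cup\Sigma$ defines a simplicial map $Z\to\K^\Sigma$.
\end{lemma}

\begin{proof}
The tree $R_e$ depends only on the cut $X(e)$. Its edge $gr$ is deleted at the time when the schedule reaches whichever of $g^{-1}X(e)$, $g^{-1}X(e)^c$ omits $\xi$. This alternative also decides whether the deletion is forward or backward. By \eqref{EqUpdate}, the cuts of the edges lying over $e$ at time $t$ therefore depend only on $X(e)$, and not on the rest of $G$. This gives the first two statements.

At time $m$ the tree $\wh\tau$ has no edges, so no cut of $D_m(G)$ crosses $P$, by Lemma~\ref{LemmaStep}(1). Hence $D_m(G)\cup\Sigma$ is a vertex of $\K^\Sigma$.
\end{proof}

The fixed point $\xi$ is what makes this lemma true. If each track were given its own root, for example its center, then an edge shared by $G$ and $G'$ could be pruned from opposite sides.

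\section{Counting}\label{SecCount}

Fix a vertex $G$, and let $L=3n+|\tau(G)|$, where $|\tau|$ is the number of edges. Each step adds one orbit of edges, so $D$ always has at most $L$ of them.

\subsection{Runs and phases}

A \emph{run} is a sequence of consecutive steps pruning edges $e_1,e_2,\dots$, in which the initial vertex of $e_i$ is the terminal vertex of $e_{i+1}$. Let $B_i,W_i$ be the cuts created by the $i$th step, and let $Y_i=B_i\cup W_i$. After that step, the two copies of $\wh e_i$ issue from the terminal vertex of $\wh e_{i+1}$. So $B_i\subset B_{i+1}$ and $W_i\subset W_{i+1}$.

A \emph{phase} is a block of consecutive steps of a run on which $B_i$ is constant, or on which $W_i$ is constant. It corresponds to sliding one end of the edge having the constant cut.

\begin{lemma}\label{LemmaPhases}
A run at the end of which $G$ is unfinished can be divided into $O(\log L)$ phases.
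\end{lemma}

\begin{proof}
The steps in which $B_i$ or $W_i$ is empty form an initial phase. We discard them. For the remaining steps, $Y_i^c$ is nonempty by Lemma~\ref{LemmaActive}(2).

Define the \emph{length} of an orbit of nontrivial cuts to be the number of orbits of edges of $D$ which have those cuts. The $i$th step subtracts $1$ from the length of $Y_i$, and adds $1$ to the lengths of $B_i$ and $W_i$. Call a maximal block of steps with constant $(B_i,W_i)$ a \emph{stretch}.

Suppose that a stretch ends with step $i$ and another begins with step $i+1$. Between these steps, the terminal vertex of $\wh e_{i+1}$ has the directions $B_i$, $W_i$, $Y_{i+1}^c$, and at least one more. It follows that $Y_i$ has length zero at this moment. It also follows that $B_{i+1}$ is either \emph{kept}, meaning equal to $B_i$, or \emph{new}, meaning that it has length zero at this moment. The same holds for $W_{i+1}$. At least one of the two is new, and if both are new then they lie in different orbits.

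Now consider a stretch other than the first and the last, with cuts $B,W,Y$. The length of $Y$ falls from some $\ell\ge1$ to zero. So $Y$ is not in the orbit of a new cut. Nor is it in the orbit of a kept cut, for then its length would not fall. Hence the stretch has exactly $\ell$ steps. At its end $Y$ has disappeared, each new cut has length $\ell$, and a kept cut has gained $\ell$.

A stretch with two new cuts increases the number of orbits in $D(G)$, and a stretch with one new cut preserves that number. So there are at most $3n-3$ stretches of the first kind. It suffices to treat a consecutive sequence of stretches of the second kind. In each of these, regard the new cut as taking over the place of $Y$. We then have a fixed set of at most $3n-3$ \emph{places}, whose lengths at the ends of the stretches are nondecreasing and lie between $1$ and $L$.

Group the stretches into maximal blocks which keep the same color. Each block is a phase. Let $u_j$ and $u_j'$ be the lengths of the kept place at the start and at the end of the $j$th block. The cut kept in block $j+1$ is the new cut of the last stretch of block $j$, so that stretch has $u_{j+1}$ steps. Therefore
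$$u_j'\ge u_j+u_{j+1}.$$
At most $(3n-3)\log_2L$ blocks satisfy $u_j'\ge2u_j$. Every other block, except possibly the last, satisfies $u_{j+1}<u_j$. Along a string of such blocks the $u_j$ strictly decrease, while the length of a given place cannot decrease. The kept places in the string are thus distinct, and the string has at most $3n-3$ members. The lemma follows.
\end{proof}

\subsection{Fingers}

At a given moment, a \emph{finger} is an active edge $e$ such that exactly one active leaf is equal to $e$ or beyond it. Its \emph{type} is the $F$-orbit of the pair consisting of the oriented edge $\wh e$ and the unordered partition $\{Y(e)\cap P,\,Y(e)\setminus P\}$.

If the finger $e$ is not an active leaf, there is a unique active edge $e'$ immediately beyond it. This edge is a finger, and its type is determined by the type of $e$, because $Y(e')$ is the only mixed direction at the terminal vertex of $\wh e$ which lies in $Y(e)$. We call the type of $e$ a \emph{successor} of the type of $e'$. The types thus form a forest, whose roots are the types of the active leaves.

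There may be exponentially many fingers. The next lemma is a finiteness statement in the spirit of Kneser and Haken: almost all of them are parallel.

\begin{lemma}\label{LemmaTypes}
If there are at least two active leaves, then the forest of types is a union of at most $C$ chains of successors.
\end{lemma}

\begin{proof}
The type of an active leaf is given by a vertex of $D$ with at least three directions, one distinguished direction, and a partition of the others. So the number of roots is bounded.

Represent a type by an oriented edge of $D$ with initial vertex $u$ and cut $Y$, together with a subset $B\subset Y$. A successor is given by a translate $P_1$ of $P$ or of $P^c$ such that $P_1\cap Y=B$. Each direction at $u$ other than $Y$ is inside $P_1$, outside $P_1$, or split by $P_1$. Call this information the \emph{pattern} of the successor; together with $B$ it determines the successor. Exactly one direction is split, namely the one leading toward the root. It is split because it contains the cut of another active leaf, and the others are not split because the successor is the type of a finger.

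So each type has a bounded number of successors, and it has at most one unless $u$ has three or more directions. It remains to bound the number of types with two successors. Given such a type, choose two successors, with cuts $P_1,P_2$. These cuts do not cross, and they agree on $Y$, which both of them split. So we may number them with $P_1\subset P_2$. We claim that the edge and the two patterns determine the type. This suffices, since up to translation there are boundedly many choices for them.

Let $B'$ and $P_1'\subset P_2'$ have the same edge and the same two patterns as $B$ and $P_1\subset P_2$.

\emph{Case 1: the split directions $U_1,U_2$ of the two patterns are different.} Then $U_1$ is inside $P_2$ and $P_2'$, and $U_2$ is outside $P_1$ and $P_1'$. Looking in $U_1$, we find that $P_1\cap P_2'$ and $P_2'\setminus P_1$ are nonempty. Looking in $U_2$, we find that $P_1\cup P_2'\ne\bdy F$. Since these two cuts do not cross, $P_1\subset P_2'$, and so $B\subset B'$. By symmetry $B=B'$.

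\emph{Case 2: the split directions are the same.} The patterns differ, so some direction is outside $P_1,P_1'$ and inside $P_2,P_2'$. Choose a point $y$ in it. For each of the two partitions of $Y$ and each of its parts, some cut of $\Sigma$ meets $Y\cup\{y\}$ in exactly that part, and some cut of $\Sigma$ meets it in that part together with $y$. The two partitions do not cross, so they have parts $A\subset A'$. If $A\ne A'$, then cuts meeting $Y\cup\{y\}$ in $A\cup\{y\}$ and in $A'$ would cross. Hence the partitions are equal.
\end{proof}

Pruning one finger disposes of all the fingers parallel to it:

\begin{lemma}\label{LemmaCopies}
Suppose that at some moment $e_1,e_2$ are fingers of the same type. Suppose that at a later moment $e_1$ is pruned, $G$ is unfinished, and there are at least three active leaves. Then at the later moment $e_2$ is pruned or inactive.
\end{lemma}

\begin{proof}
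Assume that $e_2$ is still unpruned and active at the later moment. By Lemma~\ref{LemmaActive}(4), at all intermediate moments $e_2$ is a finger and there are at least three active leaves.

At the first moment there is $g\in F$ with $g\wh e_2=\wh e_1=(e_1,Q)$, such that $P$ and $gP$ induce the same partition of $Y=gY(e_2)$. The component $Q$ contains the distinct edges $s_1=r$ and $s_2=gr$. Let $H_1,H_2$ be the cuts of $s_1,s_2$ pointing away from each other. Equality of the two nontrivial partitions gives
$$Y\subset H_1\cup H_2 .$$
We follow the edge $g\wh e_2$, with its cut $Y$, as the unfolding proceeds. Suppose that a step deletes an edge $s$ from its component, and let $H$ be the cut of $s$ pointing away from $s_2$.

If $s$ is not on the segment from $s_1$ to $s_2$, then $H$ is inside $H_1$, inside $H_2$, or disjoint from both. By \eqref{EqUpdate} and $(**)$, either $Y$ shrinks or it is enlarged by a set $H$ which meets it. In both cases the inclusion $Y\subset H_1\cup H_2$ persists.

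Eventually $s_1$ is deleted, so there is a first step at which $s$ lies on the segment. Then $H$ contains $H_1$ and is disjoint from $H_2$. If the deletion is forward, $Y$ becomes a subset of $H_2$. This makes $e_2$ inactive, contrary to assumption.

So the deletion is backward. Let $e_3$ be the edge of $\tau$ which is being pruned. Just before this step, $s$ and $s_2$ induce the same partition of $Y$. Hence some translation takes $\wh e_2$ to the reverse of $\wh e_3$ and takes the color partition of $Y(e_2)$ to the color partition of $Y(e_3)^c$. At least two of the active leaves are incomparable with $e_3$. They give two edges with disjoint mixed cuts in the half-tree behind $\wh e_3$, pointing away from $\wh e_3$. There is no such pair in the half-tree ahead of $\wh e_2$, because $e_2$ is a finger. This is a contradiction.
\end{proof}

\section{Filling cycles in the spine}\label{SecMoves}

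\subsection{Moving a subcomplex into $\K^\Sigma$}

\begin{definition}\label{DefMove}
Let $f,f'\colon Z\to\K$ be simplicial maps. The \emph{displacement} of a vertex $G$ of $Z$ is $d(f(G),f'(G))$. The pair $(f,f')$ is a \emph{move} if each vertex $G$ of displacement greater than $2$ can be labelled by a one-edge splitting $S$, so that $f(G),f'(G)\in\K^S$, and so that adjacent labelled vertices have the same label.
\end{definition}

\begin{proposition}\label{PropMoves}
Let $Z\subset\K$ be a connected subcomplex with at most $N$ vertices, where $N\ge2$, and let $\Sigma$ be a one-edge splitting contained in one of its vertices. Then the inclusion $Z\to\K$ is joined to a map $Z\to\K^\Sigma$ by a sequence of $O(N^5)$ moves.
\end{proposition}

\begin{proof}
If $G'\subset G$, each vertex of the tree of $G'$ has a preimage with at most $2n-2$ vertices. So $|\tau(G')|\le|\tau(G)|$ and $|\tau(G)|+1\le(2n-2)(|\tau(G')|+1)$. Some vertex of $Z$ has empty track, and therefore $\log L=O(N)$ for every vertex of $Z$, and $\log(1+|\X|)=O(N)$.

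\smallskip\textbf{Levels.} For $X\in\X$ let $\omega(X)$ be the number of members of $\X$ contained in $X$, and define the \emph{level} of $X$ to be $\lfloor\log_2\omega(X)\rfloor$. There are $O(N)$ levels. A cut of level $j$ cannot contain two disjoint cuts of level~$j$.

Our schedule treats the levels in increasing order. Suppose that all cuts of level less than $j$ have been pruned. Given an unpruned cut $X$ of level $j$, the \emph{round at $X$} prunes all the unpruned members of $\X$ contained in $X$, in order of increasing $\omega$. These cuts all have level $j$. Those belonging to any one track are nested or disjoint, because they omit $\xi$ and do not cross, and so they are nested. Thus
\begin{itemize}
\item[] \emph{for each vertex of $Z$, the steps of a round form a single run.}
\end{itemize}

\textbf{Choosing the rounds.} Consider a vertex $G$. Call an edge of $\tau(G)$ of level $j$ \emph{live} if it is active and is not beyond another edge of level $j$. Live edges are pairwise incomparable fingers, so their number is at most the number of active leaves. While $G$ is unfinished, no new live edges appear.

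So long as $G$ is unfinished and has a live edge, we perform a round chosen as follows. If there are at most two active leaves, use the cut of any live edge; at most two such rounds are needed. Otherwise, by Lemma~\ref{LemmaTypes}, one chain of successors contains the types of at least a fraction $1/C$ of the live edges. Among these edges choose one, $e$, whose type comes last in the chain, and perform the round at $X(e)$. Each of these live edges has the same type as an edge pruned in that round. By Lemma~\ref{LemmaCopies}, afterwards either $G$ is finished, or it has at most two active leaves, or none of these edges is live. So after $O(N)$ rounds, $G$ is finished or has no live edges.

Do this for each vertex of $Z$ in turn. Then prune all the remaining cuts of level $j$, in order of increasing $\omega$. In this last stage each unfinished $G$ has only inactive edges pruned, so $D_t(G)$ is constant, by Lemma~\ref{LemmaActive}. Each finished $G$ stays in $\K^\Sigma$. So the last stage is a single move, with all labels equal to~$\Sigma$.

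This defines a schedule having $O(N^3)$ rounds. By Lemma~\ref{LemmaSimplicial}, one further move, with displacements at most $1$, takes $D_m$ to a map into $\K^\Sigma$. It remains to divide a round into $O(N^2)$ moves.

\smallskip\textbf{Dividing a round into moves.} For each vertex $G$, divide those steps of the round after which $G$ is still unfinished into $O(N)$ phases, using Lemma~\ref{LemmaPhases}. For each phase, choose a color whose cut is constant on it. Mark the time of the first step of each phase, and the time at which $G$ becomes finished if this happens in the round. In all there are $O(N^2)$ marked times. For a marked time $t$, the pair $(D_{t-1},D_t)$ is a move, since its displacements are at most~$2$.

Let $J$ be a maximal interval of unmarked times in the round, and let $f,f'$ be the maps $D_t$ just before and just after $J$. We show that $(f,f')$ is a move. No vertex becomes finished during $J$. Let $G$ have displacement greater than $2$. If $G$ is finished, label it $\Sigma$. If not, its steps in $J$ belong to a single phase, which began before $J$. The constant cut of this phase is nontrivial, since some step of the phase prunes an active edge. It is created anew by every step of the phase, so it belongs to both $f(G)$ and $f'(G)$. Label $G$ by its orbit.

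Let $G'\subset G$ be adjacent labelled vertices. If $G'$ is finished then so is $G$, and the labels agree. Suppose that $G$ is finished and $G'$ is not. Throughout $J$ we have $D_t(G')\subset D_t(G)$, so no cut of $D_t(G')$ crosses $P$. By Lemma~\ref{LemmaActive}(2), pruning an active edge of $\tau(G')$ would finish $G'$. So $f(G')=f'(G')$, which is impossible for a labelled vertex.

Finally suppose that both are unfinished. By Lemma~\ref{LemmaSimplicial}, each step of $G'$ in $J$ is also a step of $G$, with the same cuts $B,W$, and there is at least one such step. If the two phases have the same chosen color, the labels therefore agree. If they have different chosen colors, then $B$ and $W$ are both constant on the steps of $G'$ in $J$. In that case $f(G')$ and $f'(G')$ are contained in the vertex of $\K$ obtained from $f(G')$ by adding the nontrivial orbits of $B$ and $W$. The displacement of $G'$ is then at most $2$, again impossible.
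\end{proof}

\subsection{The effect of a move on a cycle}

\begin{lemma}\label{LemmaMove}
Let $(f,f')$ be a move and let $z$ be a $k$-cycle in $Z$, with $k\ge1$. Then
$$f'(z)-f(z)=\bdy c+\sum_S y_S ,$$
where each $y_S$ is a cycle in $\K^S$, and $\norm c+\sum_S\norm{y_S}\le C\norm z$.
\end{lemma}

\begin{proof}
Call a simplex of $Z$ \emph{small} if its vertices have displacement at most $4$. Displacements of adjacent vertices differ by at most $2$. So in a simplex which is not small, all vertices are labelled, with a common label.

On the small simplices $s$ we construct, by induction on dimension, chains $h(s)$ of volume at most $C$ satisfying
$$\bdy h(s)=f'(s)-f(s)-h(\bdy s),$$
and such that $h(s)$ lies in $\K^S$ whenever all vertices of $s$ have label $S$. For a vertex this is possible because $\K^S$ is connected, and there are finitely many orbits of triples consisting of $S$ and two vertices of $\K^S$ at distance at most $4$ in $\K$. For a higher simplex, the right hand side is a cycle of bounded volume in $\K$, or in $\K^S$, and these complexes are contractible with finite filling functions.

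Write $z=z_0+\sum_Sz_S$, where $z_0$ is the part on small simplices and $z_S$ is the part on the other simplices with label $S$. A $(k-1)$-simplex which is not small and has label $S$ is a face only of simplices of the same kind. Its coefficient in $\bdy z_S$ thus equals its coefficient in $\bdy z$, which is zero. So $\bdy z_S$ is supported on small simplices, all of whose vertices have label $S$. Put
$$y_S=f'(z_S)-f(z_S)-h(\bdy z_S),\qquad c=h(z_0).$$
Then $y_S$ is a cycle in $\K^S$ with $\norm{y_S}\le C\norm{z_S}$, and $\norm c\le C\norm{z_0}$. The required equation follows from $\bdy z_0=-\sum_S\bdy z_S$.
\end{proof}

\subsection{Proofs of Theorems~\ref{ThmTop} and~\ref{ThmReduction}}

Let $z$ be a $k$-cycle in $\K$ of volume $V\ge1$, with $k\ge1$. Suppose first that its support $Z$ is connected. Then $Z$ has at most $(k+1)V$ vertices. Apply Proposition~\ref{PropMoves}, and apply Lemma~\ref{LemmaMove} to each of the $O(V^5)$ moves. The image of $z$ under the last map is a cycle in $\K^\Sigma$ of volume at most $V$. We obtain
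\begin{equation}\label{EqDecomp}
z=\bdy c+\sum_iy_i,\qquad\norm c\le CV^6,\qquad\sum_i\norm{y_i}\le CV^6,\qquad\norm{y_i}\le CV,
\end{equation}
where each $y_i$ is a cycle in one of the subcomplexes $\K^S$. Adding these decompositions over the components of the support, we get \eqref{EqDecomp} for an arbitrary $z$.

\begin{proof}[Proof of Theorem~\ref{ThmReduction}]
The inequality $\Phi\preceq\FV^{k+1}_\K$ is Lemma~\ref{LemmaRetract}. For the other, at most $CV^6$ of the cycles $y_i$ in \eqref{EqDecomp} are nonzero, and each bounds a chain of volume at most $\Phi(CV)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmTop}]
Take $k=2n-4$. By \eqref{EqDecomp} and Lemma~\ref{LemmaFibers}, the cycle $z$ bounds a chain of volume at most
$$\norm c+C\sum_i\norm{y_i}^2=O(V^7).$$

For the lower bound we use the subgroup theorem of \cite{HMP}: if $\Gamma$ has a finite classifying space of dimension $k+1$, and $\Lambda<\Gamma$ has type $F_{k+1}$, then $\FV^{k+1}_\Lambda\preceq\FV^{k+1}_\Gamma$. A torsion free, finite index subgroup $\Gamma$ of $\Out(F_n)$ has the finite classifying space $\K/\Gamma$ of dimension $2n-3$, and it contains a copy of $\Z^{2n-3}$ \cite{CV}. Boundaries of cubes show that $\FV^{2n-3}_{\Z^{2n-3}}(V)\succeq V^{(2n-3)/(2n-4)}$.
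\end{proof}

\subparagraph{Remark.} One might hope to iterate the reduction, applying it next inside $\K^S$. The unfolding does preserve $S$ when $\Sigma$ is compatible with $S$. But some of the resulting phases slide an end of the edge dual to $S$ itself, and for those Lemma~\ref{LemmaMove} returns a cycle in $\K^S$ and makes no progress. This cannot always be avoided, since the exponential Dehn function of $\Out(F_3)$ has to be accounted for. To extend Theorem~\ref{ThmTop} to lower dimensions by this method, one would have to fill those cycles by other means.

\end{document}
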